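# Optimal moment conditions for local universality in the circular law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the eigenvalues of an $N\times N$ matrix with i.i.d. centered entries of unit variance, on the scale of their spacing. For real and complex entries, we prove that Ginibre statistics hold at the spectral edge if and only if $t^{8/3}\mathbb P(|x|>t)\to0$. With $8/3+\varepsilon$ moments, the spectral radius and the rightmost eigenvalue have Gumbel fluctuations, for real as well as complex matrices. In the bulk we prove universality for genuinely complex entries under finite variance alone.

## 1. Introduction

Let $x$ be a fixed random variable with $\mathbb Ex=0$ and $\mathbb E|x|^2=1$. Let $X=N^{-1/2}(x_{ij})_{i,j\le N}$, where the $x_{ij}$ are independent copies of $x$, and let $\lambda_1,\dots,\lambda_N$ be its eigenvalues. We say that $x$ has *class* $\beta=1$ if it is real, and class $\beta=2$ if $\mathbb Ex^2=0$. For Gaussian $x$ these are the real and complex Ginibre ensembles.

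### Previous results

On the global scale, finite variance suffices both for the circular law [23] and for convergence of the spectral radius [2]. The local theory has required much more.

* Bourgade, Yau and Yin [4] and Yin [25] proved the local circular law for subexponential entries. Tao and Vu [24] proved local universality when four moments match the Gaussian ones.
* Cipolloni, Erdős and Schröder [5] proved edge universality when all moments are finite. He [11] extended it to sparse matrices.
* Maltsev and Osman [15] proved bulk universality for complex entries with all moments finite. For real entries see [8, 16]. Osman [17] reached $4+\varepsilon$ moments in the complex case.
* Cipolloni, Erdős and Xu [7] proved Gumbel universality for complex light-tailed entries, solving a conjecture of Bordenave and Chafaï. They left the real case for future work.

To my knowledge, local universality was not known for any entry law with infinite fourth moment. For Wigner matrices, Lee and Yin [14] showed that $t^4\mathbb P(|x|>t)\to0$ is necessary and sufficient at the edge, and Aggarwal [1] proved bulk universality with $2+\varepsilon$ moments.

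### New results

Point processes converge in law for the vague topology. For $|\omega|=1$ put
$$\Xi_{N,\omega}=\sum_j\delta_{\sqrt N(\lambda_j/\omega-1)}.$$
For the Ginibre ensembles this converges to a process $\Pi_\omega$ [3]. If $\beta=1$ and $\omega=\pm1$, the limit is Pfaffian. Otherwise it is determinantal, with a Hermitian kernel and intensity $\frac1{2\pi}\operatorname{erfc}(\sqrt2\operatorname{Re}w)$.

**Theorem 1 (edge).** *Let $x$ have class 1 or 2. If*
$$\lim_{t\to\infty}t^{8/3}\,\mathbb P(|x|>t)=0,\tag{T}$$
*then $\Xi_{N,\omega}\Rightarrow\Pi_\omega$ for every $\omega$. If (T) fails, this convergence fails for almost every $\omega$.*

**Theorem 2 (extremes).** *Let $x$ have class $\beta\in\{1,2\}$, with $\mathbb E|x|^{8/3+a}<\infty$ for some $a>0$. Let $(Z_N,\gamma_N)$ be either of the pairs*
$$\Big(\max_j|\lambda_j|,\ \log\frac N{2\pi\log^2N}\Big),\qquad\Big(\max_j\operatorname{Re}\lambda_j,\ \frac12\log\frac N{2\pi^4\log^5N}\Big).$$
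*Then, for every $y\in\mathbb R$,*
$$\mathbb P\Big(Z_N\le1+\sqrt{\frac{\gamma_N}{4N}}+\frac y{\sqrt{4N\gamma_N}}\Big)\longrightarrow\exp\Big(-\frac\beta2e^{-y}\Big).$$

This includes matrices of independent random signs.

**Theorem 3 (bulk).** *Suppose that the covariance matrix of $(\operatorname{Re}x,\operatorname{Im}x)$ is nonsingular. Then, for every $|z_0|<1$, the process $\sum_j\delta_{\sqrt N(\lambda_j-z_0)}$ converges to the determinantal process with kernel $\pi^{-1}e^{z\bar w-|z|^2/2-|w|^2/2}$.*

Theorem 3 assumes no moment beyond the second. It does not cover real entries.

The exponent $8/3$ arises as follows. At the edge, the off-diagonal entries of $(X-z)^{-1}$ have size $N^{-1/4}$. A single entry therefore matters once $|x_{ij}|\gtrsim N^{3/4}$, and (T) says that no entry is that large.

The edge proofs use neither Hermitization nor a local law. The number of eigenvalues inside a contour is a locally constant function of the matrix. We multiply it by a resolvent cutoff which controls its own derivatives. This gives a one-sided comparison (§2) that needs resolvent estimates only for Gaussian matrices (§3). Theorems 1 and 2 follow in §§4–5. Section 6 is independent of these and proves Theorem 3.

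We write $\langle A\rangle=N^{-1}\operatorname{Tr}A$, and $\|A\|_2$ for the Hilbert–Schmidt norm. "With overwhelming probability" (w.o.p.) means with probability $1-O(N^{-D})$ for every $D$.

## 2. A comparison inequality

Let $\Gamma$ be a finite family of circles and rectangle boundaries, each of length at least $\ell$. Fix an even integer $p\ge4$. For $f$ holomorphic near $\Gamma$, set
$$\|f\|_\Gamma^p=\ell^{-1}\int_\Gamma\big(|f|^p+|\ell f'|^p\big)\,|dz|.$$
Averaging over an arc of length $\ell$ gives $\sup_\Gamma|f|\le2\|f\|_\Gamma$. Hence $\|fg\|_\Gamma\le4\|f\|_\Gamma\|g\|_\Gamma$.

For a matrix $A$ with resolvent $R(z)=(A-z)^{-1}$, define
$$Q(A)=\sum_{i,j}\|R_{ij}\|_\Gamma^3,$$
with $Q(A)=\infty$ if $\Gamma$ meets the spectrum. A *counting event* requires that no eigenvalue lie on $\Gamma$ and that the vector of eigenvalue counts inside the curves belong to a given set.

**Lemma 4.** *Let $A_1$ and $A_0$ be $N\times N$ matrices with i.i.d. entries distributed as $a$ and $g$, respectively. Put*
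$$\delta_1=|\mathbb Ea-\mathbb Eg|,\quad\delta_2=|\mathbb Ea^2-\mathbb Eg^2|+\big|\mathbb E|a|^2-\mathbb E|g|^2\big|,\quad\delta_3=\mathbb E|a|^3+\mathbb E|g|^3.$$
*For every counting event $\mathcal E$ and every $M>0$, with $\vartheta=(M/N^2)^{1/3}$,*
$$\mathbb P(A_1\in\mathcal E)\ge\mathbb P\big(A_0\in\mathcal E,\ Q(A_0)\le M\big)-CN^2\Big(\sum_{k=1}^3\delta_k\vartheta^k+\mathbb P(|g|>cM^{-1/3})\Big).$$
*The constants $c,C>0$ depend only on $p$.*

*Proof.* Let $\chi:\mathbb R_+\to[0,1]$ be smooth, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put $F(A)=\chi(Q(A)/M)1_{\mathcal E}(A)$.

*Step 1: changing one entry.* Suppose $Q(A)\le8M$, and set
$$\theta_{ij}(A)=\|R_{ji}\|_\Gamma+M^{-1/3}\Big(\sum_k\|R_{ki}\|_\Gamma^3\Big)^{1/3}\Big(\sum_k\|R_{jk}\|_\Gamma^3\Big)^{1/3}.$$
Then
$$\sum_{i,j}\theta_{ij}^3\le4(Q+Q^2/M)\le CM.\tag{1}$$

Write $\theta=\theta_{ij}(A)$ and $A^b=A+be_ie_j^T$. Suppose $|b|\theta\le c_1$ for a small constant $c_1$. By (1), this holds whenever $|b|\le cM^{-1/3}$. We have
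$$\det(A^b-z)=(1+bR_{ji})\det(A-z),\qquad R^b=R+\sum_{n\ge1}(-b)^nR_{ji}^{n-1}Re_ie_j^TR.$$
By Rouché's theorem, $A^b$ and $A$ have the same counts. In the norm $(\sum_{k,l}\|\cdot_{kl}\|_\Gamma^3)^{1/3}$, the $n$th term of the series is at most $M^{1/3}(4|b|\theta)^n$. Column $i$ and row $j$ of $R$ are simply divided by $1+bR_{ji}$. Consequently
$$|Q(A^b)^{1/3}-Q(A)^{1/3}|\le M^{1/3}/10,\qquad\theta_{ij}(A^b)\le4\theta.\tag{2}$$

Away from zero, the $k$th derivative of $f\mapsto\|f\|_\Gamma^3$ has norm at most $C\|f\|_\Gamma^{3-k}$ for $k\le3$. This map is therefore $C^2$ with Lipschitz second derivative. Summing its Taylor expansion over the entries and using Hölder's inequality gives
$$|F(A^b)-P(b)|\le C|b|^3\theta^3.\tag{3}$$
Here $P$ is a quadratic polynomial in $(\operatorname{Re}b,\operatorname{Im}b)$ whose coefficients of degree $k$ are $O(\theta^k)$. Since $0\le F\le1$, inequality (3) also holds when $|b|\theta>c_1$. So it holds for all $b\in\mathbb C$.

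*Step 2: interpolation.* We use the interpolation of Knowles and Yin [13]. Let $A_t$ have i.i.d. entries, each drawn from the law of $a$ with probability $t$ and from the law of $g$ otherwise. Then
$$\frac d{dt}\mathbb EF(A_t)=\sum_{i,j}\mathbb E\big[F(B^a)-F(B^g)\big],$$
where $B$ is $A_t$ with entry $(i,j)$ set to zero, and $a,g$ are independent of $B$.

Suppose $Q(B)>4M$ and $|g|\le cM^{-1/3}$. Then $F(B^g)=0$, since otherwise (2), applied to $B^g$, would give $Q(B)\le4M$. Also $F(B^a)\ge0$. Using (3) when $Q(B)\le4M$, we find that the $(i,j)$ term is at least
$$-\mathbb P(|g|>cM^{-1/3})-C\sum_{k=1}^3\delta_k\,\mathbb E\big[\theta_{ij}(B)^k;\ Q(B)\le4M\big].$$

We may assume that $\delta_3M$ is small, since otherwise the lemma is trivial. Then $|(A_t)_{ij}|\le cM^{-1/3}$ with probability at least $1/2$, independently of $B$. On this event, (2) shows that $Q(B)\le4M$ implies $Q(A_t)\le8M$ and $\theta_{ij}(B)\le4\theta_{ij}(A_t)$. By (1) and Hölder's inequality,
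$$\sum_{i,j}\mathbb E\big[\theta_{ij}(B)^k;Q(B)\le4M\big]\le C\,\mathbb E\Big[\sum_{i,j}\theta_{ij}(A_t)^k;Q(A_t)\le8M\Big]\le CN^2\vartheta^k.$$
Integrating over $t$ finishes the proof. ∎

## 3. Gaussian estimates

In this section $G$ has i.i.d. centered Gaussian entries with
$$\mathbb E|G_{ij}|^2=1/N,\qquad\mathbb EG_{ij}^2=\tau/N,\qquad\tau\in[0,\tfrac12]\cup\{1\}.$$
Its law is invariant under real orthogonal conjugation. Write
$$R=(G-z)^{-1},\qquad\delta=|z|^2-1,\qquad s=\sqrt N\delta_+,\qquad d(z)=\max(\delta,N^{-1/2}).$$
We work in $\mathcal D=\{-s_0N^{-1/2}\le\delta\le24\}$, with $s_0$ fixed.

We use the following identity. Let $T$ be a deterministic $n\times n$ matrix, and let $\Theta$ have independent centered columns $\xi$ with $\mathbb E\xi\xi^*=N^{-1}I$. Expanding by columns gives
$$\mathbb E|\det(T+\Theta)|^2=\sum_{k=0}^n\frac{k!}{N^k}\,\mathrm e_{n-k}(T^*T),\tag{4}$$
where $\mathrm e_j$ is the $j$th elementary symmetric function of the eigenvalues. The right side is increasing in the singular values of $T$.

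**Lemma 5.** *For $0<\varepsilon<1/2$ there are $c,C>0$, depending only on $\varepsilon$ and $s_0$, with the following property. Put*
$$\Phi(z)=\begin{cases}e^{-(1/2-\varepsilon)s^2},&0\le\delta\le c|\operatorname{Im}z|,\\ e^{-cs^2},&\text{otherwise}.\end{cases}$$
*For large $N$ and $z\in\mathcal D\setminus\mathbb R$:*

(a) *$\mathbb P\big(\|R\|_2\ge t\sqrt{N/d(z)}\big)\le C\Phi(z)/t$ for all $t\ge C$;*

(b) *the intensity of eigenvalues of $G$ at $z$ is at most $CN\Phi(z)$.*

*Proof.* The computation is related to Edelman's computation of the real Ginibre density [9].

Adjoin to $G$ an independent column $\xi$ of the same law, indexed by 0. Let $\widehat G=[\xi,G]$, $P=[0,I]$ and $Y=\widehat G-zP$. The unit kernel vector $v$ of $Y$ satisfies
$$|v_0|^{-2}=1+\|R\xi\|^2.\tag{5}$$

*Step 1: coordinates.* Choose the phase of $v$ so that $m=v^Tv\ge0$. Almost surely $m<1$; for $\tau=1$ this uses $z\notin\mathbb R$. Write
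$$v=\sqrt{\tfrac{1+m}2}\,f_1+i\sqrt{\tfrac{1-m}2}\,f_2,$$
with $f_1,f_2$ real and orthonormal. Let $q\in\mathbb R^2$ be the pair of their 0th coordinates.

The space $\mathbb{CP}^N$ has volume $\pi^N/N!$. Under its uniform law, $m$ and $q$ are independent, with densities
$$Nm(1-m^2)^{(N-2)/2},\qquad\tfrac{N-1}{2\pi}(1-|q|^2)^{(N-3)/2}.$$
The first comes from the eigenvalue density of a real $2\times2$ Wishart matrix. The second is the law of two coordinates of a uniform point on the sphere.

Put $\kappa=\tau m$ and $w=zPv$. Let $S$ be the Gram matrix of the two vectors $\sqrt{2/(1+\kappa)}\operatorname{Re}w$ and $\sqrt{2/(1-\kappa)}\operatorname{Im}w$. Let $Z$ be the real $2\times2$ matrix of multiplication by $z$, and let $D_m=\operatorname{diag}(\sqrt{1+m},\sqrt{1-m})$. Then
$$S=\Lambda(I-qq^T)\Lambda^T,\qquad\Lambda=D_\kappa^{-1}ZD_m,\qquad\det S=|z|^4\frac{(1-m^2)(1-|q|^2)}{1-\kappa^2}.\tag{6}$$

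For fixed $v$, the density of $\widehat Gv$ at $w$ is
$$(N/\pi)^N(1-\kappa^2)^{-N/2}e^{-N\operatorname{Tr}S/2}.$$
By the Kac–Rice formula, the density of the kernel on $\mathbb{CP}^N$ is this quantity times
$$J=\mathbb E\big[|\det(Y|_{v^\perp})|^2\,\big|\,Yv=0\big].$$

*Step 2: the Jacobian.* For $v^\perp$ use the orthonormal basis consisting of $u=(\bar v-mv)/\sqrt{1-m^2}$ and a real basis of $\{f_1,f_2\}^\perp$. The restriction of $\widehat G$ to the latter space is independent of $(Yv,Yu)$. The restriction of $P$ to it is a contraction with least singular value $|q|$.

Project these $N-1$ columns onto $(Yu)^\perp$ and apply (4), with singular values bounded by $|z|,\dots,|z|,|z||q|$. With $j=\mathbb E[\|Yu\|^2\mid Yv=0]$, we get
$$J\le j\,|z|^{2N-2}\sum_{k\ge0}|z|^{-2k}\Big(\frac kN+|q|^2\Big)e^{-k(k-1)/(2N)}\lesssim j\,|z|^{2N}(1+\sqrt N|q|^2).$$
If $\tau\le1/2$, Gaussian regression gives $j\lesssim1$. If $\tau=1$, then $Y\bar v=(\bar z-z)P\bar v$, so $j\le4(\operatorname{Im}z)^2/(1-m^2)$.

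Define $\mathcal I=\operatorname{Tr}S-\log\det S-2$, and
$$\Delta=m\quad(\tau\le\tfrac12),\qquad\Delta=\frac{2m|\operatorname{Im}z|}{\sqrt{1-m^2}}\quad(\tau=1).$$
Multiply the factors above, and use (6) and Stirling's formula. In both cases the density of $(\Delta,q)$ is at most
$$CN^{3/2}\Delta\,(1+\sqrt N|q|^2)(\det S)^{-3/2}e^{-N\mathcal I/2}.\tag{7}$$

*Step 3: integration.* We have $(\det S)^{-1}\le e^{\mathcal I+2}$, $\operatorname{Tr}S\lesssim1+\mathcal I$ and $\mathcal I\gtrsim\min(1,\|S-I\|_2^2)$. We claim that
$$\Delta+|q|^2\lesssim(\delta_++\sqrt{\mathcal I})\,e^{C\mathcal I}.\tag{8}$$

Suppose first that $h=\delta_++\sqrt{\mathcal I}$ is small. By (6), $1-|q|^2\ge|z|^{-4}\det S$. Thus $|q|^2\lesssim h$ and $\Lambda\Lambda^T=I+O(h)$. For $\tau=1$, the two singular values of $\Lambda$ differ by exactly $\Delta$. For $\tau\le1/2$, their ratio is at least $\exp(\operatorname{artanh}m-\operatorname{artanh}\kappa)\ge e^{m/2}$. In both cases $\Delta\lesssim h$.

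If $h$ is not small, only $\Delta$ in the case $\tau=1$ needs a bound. There $\Delta^2\le\|\Lambda\|_2^2\lesssim\operatorname{Tr}S/\det S$. This proves (8).

Now integrate (7) over the shells $k\le N\mathcal I<k+1$, using (8) and $q_1^2\le2|v_0|^2$. For all $b>0$ and $y\ge0$,
$$\mathbb P\big(|v_0|\le bN^{-1/4},\ N\mathcal I\ge y\big)\lesssim b\sum_{k\ge\lfloor y\rfloor}(1+s+\sqrt k)^4e^{-k/2+Ck/N}.\tag{9}$$

*Step 4: the exponent.* Computing $\|w\|^2$ in two ways gives
$$\delta-|z|^2|v_0|^2=\tfrac{1+\kappa}2(S_{11}-1)+\tfrac{1-\kappa}2(S_{22}-1)\le\sqrt{\tfrac{1+\kappa^2}2}\,\|S-I\|_2.\tag{10}$$
Suppose $\delta>0$ and $|v_0|^2\le\delta/t^2$, with $t\ge C$. Then (10) gives $N\mathcal I\gtrsim s^2$.

If also $\delta\le c|\operatorname{Im}z|$, then $N\mathcal I\ge(1-\varepsilon)s^2$. Indeed, if $\mathcal I\le\delta^2$, then (8) gives $\Delta\lesssim\delta$, so $\kappa=O(c)$. Moreover $\mathcal I=(\frac12+O(c))\|S-I\|_2^2$. The assertion follows from (10) for small $c$ and large $C$.

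Apply (9) with $b=\max(s,1)^{1/2}/t$, taking $y=0$ when $s\le1$. This gives
$$\mathbb P\big(|v_0|\le\sqrt{d(z)}/t\big)\lesssim\Phi(z)/t.$$
Given $G$, the Paley–Zygmund inequality gives $\|R\xi\|^2\ge\|R\|_2^2/(2N)$ with probability at least $1/12$. With (5), this proves (a).

*Step 5: eigenvalues.* Apply Kac–Rice to $(z,v)\mapsto(G-z)v$ on $\mathbb C\times\mathbb{CP}^{N-1}$. Use the same coordinates, now with $Y=G-z$, $P=I$ and $q=0$. The columns of the Jacobian are $-v$, $Yu$ and $N-2$ further columns. By (4), its conditional second moment is at most
$$C\sqrt N|z|^{2N}\,\mathbb E[\|v\wedge Yu\|^2\mid Yv=0].$$
The last expectation is $O(1)$ for $\tau\le1/2$, and equals $4(\operatorname{Im}z)^2$ for $\tau=1$. The volume is now $\pi^{N-1}/(N-1)!$, and $m$ has density $(N-1)m(1-m^2)^{(N-3)/2}$. The intensity is therefore at most
$$CN^2\int\Delta\,(\det S)^{-3/2}e^{-N\mathcal I/2}\,d\Delta.$$
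By (8), the $k$th shell contributes at most $CN(1+s+\sqrt k)^2e^{-k/2+Ck/N}$. Step 4 applies with $v_0$ replaced by 0, and (b) follows. ∎

**Proposition 6.** *Let $N^{-1}\le\ell\le1$ and $L=|\Gamma|/\ell\le N^2$. Let $U$ be the closed $2\ell$-neighborhood of $\Gamma$. Suppose that $U\subset\mathcal D$ and that $d(z)\ge d$ on $U$, where $N^{-1/2}\le d\le N^{-1/3}$. Put $\mathcal A=\ell^{-2}\int_U\Phi$. Then, for $t\ge1$,*
$$\mathbb P\Big(\operatorname{spec}G\cap U=\varnothing,\ \ Q(G)>t^7(1+\mathcal A)^6L^{3/p}N^{1/2}d^{-3/2}\Big)\le C/t+o(1),$$
*where $C$ depends only on $p,\varepsilon,s_0$.*

*Proof.* Work on the event $\operatorname{spec}G\cap U=\varnothing$. Let $U'$ be the $\ell$-neighborhood of $\Gamma$, and let $\mu_0=C\sqrt{N/d}$. Since $\|R\|_2^{1/2}$ is subharmonic on $U$,
$$\sup_{U'}(\|R\|_2/\mu_0)^{1/2}\le1+\ell^{-2}\int_U(\|R\|_2/\mu_0)^{1/2}1_{\|R\|_2>\mu_0}.$$
By Lemma 5(a), the last term has expectation $O(\mathcal A)$. So, outside probability $C/t$,
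$$\sup_{U'}\|R\|_2\le\mu:=t^2(1+\mathcal A)^2\sqrt{N/d}.\tag{11}$$
Note that $\mu\ge N^{2/3}$.

For a Haar orthogonal matrix $O$ and any matrix $T$, the standard moment bounds for linear and quadratic forms on the sphere give
$$\big\|(OTO^T)_{ij}-\delta_{ij}\langle T\rangle\big\|_{L^p}\le C_p\|T\|_2/N.\tag{12}$$

We claim that, for each fixed $z\in\mathcal D\setminus\mathbb R$,
$$|\langle R\rangle|\le C(1+N^{-3/4}\|R\|_2)\quad\text{w.o.p.}\tag{13}$$
Let $\nu$ be a unit kernel vector of rows $2,\dots,N$ of $G-z$, chosen independently of row 1. It is parallel to $Re_1$, so
$$|1+zR_{11}|=|(G\nu)_1|\,\|Re_1\|.$$
Condition on the orthogonal conjugacy class of $G$. With probability at least $1/2$ we have both $|R_{11}-\langle R\rangle|\lesssim\|R\|_2/N$ and $\|Re_1\|\lesssim\|R\|_2/\sqrt N$. If (13) fails, these bounds force $|(G\nu)_1|>N^{-1/4}$. That event has probability at most $Ce^{-c\sqrt N}$, which proves the claim.

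On $U'$ the function $\langle R\rangle$ is $\ell^{-2}$-Lipschitz. Applying (13) on a net and using (11), we obtain $\sup_{U'}|\langle R\rangle|\lesssim\mu N^{-2/3}$. By Cauchy's estimate, $\ell R'$ satisfies this bound and (11) on $\Gamma$.

All these bounds are conjugation invariant. When they hold, (12) and Jensen's inequality give
$$\mathbb E_OQ(OGO^T)\lesssim L^{3/p}\sum_{i,j}\big(\mu/N+\delta_{ij}\mu N^{-2/3}\big)^3\lesssim L^{3/p}\mu^3/N.$$
Markov's inequality finishes the proof. ∎

## 4. Sufficiency of (T) and the Gumbel laws

Let $G$ be the Ginibre matrix of the same class as $x$. Put $T=N^{3/4}$, so that $N^2=T^{8/3}$. Integrating the tail bound (T) gives
$$\mathbb E\big[|x|^k;|x|>T\big]=o(T^{k-8/3})\quad(k=0,1,2),\qquad\mathbb E\big[|x|^3;|x|\le T\big]=o(T^{1/3}).$$
In particular, truncation at $T$ changes $X$ with probability $o(1)$.

Apply Lemma 4 to the entries $N^{-1/2}x1_{|x|\le T}$, with $M=KN^{5/4}$. Then $N^{-1/2}\vartheta=K^{1/3}/T$, so every error term tends to zero. For fixed $K$ and any sequence of counting events,
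$$\mathbb P(X\in\mathcal E)\ge\mathbb P\big(G\in\mathcal E,\ Q(G)\le KN^{5/4}\big)-o(1).\tag{14}$$
If $\mathbb E|x|^{8/3+a}<\infty$ with $0<a<1/3$, each moment estimate above gains a factor $T^{-a}$. Then (14) also holds for $K=N^{a/2}$.

**Proof of sufficiency in Theorem 1.** Fix finitely many rectangles whose boundaries almost surely contain no point of $\Pi_\omega$. Let $\Gamma$ consist of the images of their boundaries under $w\mapsto\omega(1+w/\sqrt N)$. Take $\ell=\epsilon N^{-1/2}$ and $p=4$.

By the Ginibre limit, $\limsup_N\mathbb P(\operatorname{spec}G\cap U\ne\varnothing)$ tends to zero with $\epsilon$. For fixed $\epsilon$, both $L$ and $\mathcal A$ are bounded. Apply Proposition 6 with $d=N^{-1/2}$ together with (14). Let $N\to\infty$, then $K\to\infty$, then $\epsilon\to0$.

For each possible vector of counts, the lower limit of its probability under $\Xi_{N,\omega}$ is then at least its probability under $\Pi_\omega$. The latter probabilities sum to one, so the counts converge in law. This implies convergence of the point processes. ∎

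**Proof of Theorem 2.** For the Ginibre ensembles the limits are known [6, 18, 19]. It is also known that the real eigenvalues of the real Ginibre matrix have modulus at most $1+O_{\mathbb P}(N^{-1/2})$ [19].

Let $r$ be the threshold in the theorem, and assume $a<1/3$. Take $\varepsilon=a/100$, $\ell=N^{-1/2-2\varepsilon}$ and $p\ge3/\varepsilon$. For the spectral radius, let $\Gamma=\{|z|=r\}$. For the rightmost eigenvalue, let $\Gamma$ consist of $\{|z|=2\}$ and the boundary of $[r,3]\times[-3,3]$. In both cases
$$\int_U\Phi\le\ell N^{-1/2+\varepsilon+o(1)}.\tag{15}$$

To verify this, first discard the part of $U$ with $|\operatorname{Im}z|\le N^{-1/2}\log N$, using $\Phi\le1$. In the first case, the rest of $U$ has $\delta=o(|\operatorname{Im}z|)$ and $s^2\sim\log N$. In the second case, $s\ge\log^2N$ except near the segment $\operatorname{Re}z=r$, $|\operatorname{Im}z|\le N^{-1/4}\log N$. Near the remaining part of that segment, $\delta=o(|\operatorname{Im}z|)$ and $s^2\ge(\frac12-o(1))\log N$. These bounds give (15).

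By Lemma 5(b), the expected number of nonreal eigenvalues in $U$ is at most $N^{-\varepsilon+o(1)}$. With probability tending to one there are no real ones either. Also $\mathcal A\le N^{3\varepsilon+o(1)}$ and $L^{3/p}\le N^\varepsilon$. Proposition 6 therefore gives $Q(G)\le N^{5/4+20\varepsilon}$ with probability tending to one.

Thus (14) gives $\mathbb P(X\in\mathcal E)\ge\mathbb P(G\in\mathcal E)-o(1)$ for all counting events. Apply this to the counts that force $Z_N<r$ and to those that force $Z_N>r$. Their Ginibre probabilities sum to $1-o(1)$, and the theorem follows. ∎

## 5. Necessity of (T)

If (T) fails, then conditioning on the absence of large entries lowers the variance enough to empty a long strip at the edge. We show that this makes an empty strip too likely.

Put $\psi(t)=\mathbb P(|x|>t)$ and $h(t)=t^{8/3}\psi(t)$, and suppose $\limsup h>0$. There are constants $h_0,C_0>0$ and a sequence $T\to\infty$ such that
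$$h(T)\ge h_0,\qquad\sup_{t\le T}h(t)\le C_0h(T).$$
If $h$ is bounded, take a sequence attaining the upper limit. Otherwise take near-record values. Along this sequence,
$$\mathbb E\big[|x|^3;|x|\le T\big]\le9C_0T^3\psi(T).\tag{16}$$

Fix a large constant $K$. Set $N=\lfloor(K/\psi(T))^{1/2}\rfloor$ and $D=\mathbb E[|x|^2;|x|>T]$. Constants below do not depend on $K$. We have $D\to0$ and
$$D\ge T^2\psi(T)\ge cK^{1/4}N^{-1/2}.\tag{17}$$

The event $\Omega=\{\max|x_{ij}|\le T\}$ has probability $e^{-K}+o(1)$. Given $\Omega$, the $x_{ij}$ are i.i.d. with mean $m$ and variance $\sigma^2$, where
$$|m|\le2\sqrt{\psi(T)D},\qquad\sigma^2=1-(1+o(1))D.$$

Let $\mathcal B=[-1,1]\times[-\pi K,\pi K]$ and $\mathcal B_\omega=\omega(1+N^{-1/2}\mathcal B)$. We claim that along a subsequence, for almost every $\omega$,
$$\liminf\mathbb P(\operatorname{spec}X\cap\mathcal B_\omega=\varnothing\mid\Omega)\ge1/2.\tag{18}$$

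This suffices. For $\omega\ne\pm1$, the count $\Pi_\omega(\mathcal B)$ is a sum of independent Bernoulli variables [12], with mean $2K$. It vanishes with probability at most $e^{-2K}<e^{-K}/2$. So (18) rules out convergence to $\Pi_\omega$.

Passing to a subsequence, one of the following cases holds throughout.

**Case 1: $D\le N^{-1/3}$.** Fix $\omega\ne\pm1$. Let $G'$ be the Gaussian matrix whose entries have the same mean and real covariance as those of $X$ given $\Omega$.

Removing the mean changes the law of $G'$ by $O(N|m|)=O(\sqrt{KD})=o(1)$ in total variation. The centered matrix is $\sigma e^{i\phi}G$, with $G$ as in §3. In class 1 we have $\tau=1$ and $\phi=0$. In class 2 we have $\tau=o(1)$.

Take $\Gamma=\partial\mathcal B_\omega$, $\ell=N^{-1/2}$ and $p=12$. Then $L\lesssim K$ and $\mathcal B_\omega\subset U$. After division by $\sigma e^{i\phi}$, the set $U$ lies in $\{\delta\ge D/2\}$, by (17). Hence $\mathcal A\lesssim Ke^{-c\sqrt K}$.

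For large $K$, Lemma 5(b) and Proposition 6 show that, with probability at least $3/4$, the matrix $G'$ has no eigenvalue in $U$ and
$$Q(G')\le M:=CK^{1/4}N^{1/2}D^{-3/2}\lesssim K^{1/4}N^{5/4}.$$
Apply Lemma 4, in which now $\delta_1=\delta_2=0$. By (16) and (17), its error is at most
$$CMN^{-3/2}\big(T^3\psi(T)+1\big)+o(1)\le\frac{CK^{1/4}}{N\sqrt{\psi(T)}}+o(1)=CK^{-1/4}+o(1).$$
This proves (18) for large $K$.

**Case 2: $D>N^{-1/3}$.** Work conditionally on $\Omega$, and write $X=X_0+N^{-1/2}m\mathbf 1\mathbf 1^T$. As in [2], we bound the second moment of the characteristic polynomial.

For $|w|=1/\sigma$, formula (4) bounds the second moments of $\det(1-wX_0)$ and of all its cofactors by $N+1$. The rank-one determinant formula then gives $\mathbb E|\det(1-wX)|^2\le CN^5$. By Jensen's formula and concavity of the logarithm,
$$\mathbb E\sum_j\log_+(|\lambda_j|/\sigma)\le C\log N.$$

Each eigenvalue with $|\lambda_j|\ge1-N^{-1/2}$ contributes at least $D/4$. The expected number of such eigenvalues is therefore $O(N^{1/3}\log N)$. Each lies in $\mathcal B_\omega$ only for a set of $\omega$ of length $O(KN^{-1/2})$. Thus the expected count in $\mathcal B_\omega$ tends to zero in $L^1(d\omega)$, and hence almost everywhere along a subsequence. This proves (18) and completes the proof of Theorem 1. ∎

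## 6. The bulk

We compare $X$ with a matrix that has the same large-entry distribution up to a small Gaussian component. We then verify the hypotheses of the Maltsev–Osman theorem for that matrix. Throughout, $x$ satisfies the assumptions of Theorem 3.

### 6.1 Moment matching with two moments

**Lemma 7.** *Let $g$ be an independent standard complex Gaussian. For small $\tau>0$ there is a centered variable $\tilde x$, whose law agrees with that of $x$ outside a fixed disc, such that $x'=\tilde x+\sqrt\tau g$ has the same real covariance as $x$, and*
$$|\mathbb E\varphi(x')-\mathbb E\varphi(x)|\le C\tau\|D^4\varphi\|_\infty\qquad\text{for all }\varphi\in C_b^4(\mathbb R^2).$$

*Proof.* Choose a disc such that $x$, conditioned to lie in it, has nonsingular covariance. Call the conditioned variable $y$, and let $p_0$ be the probability of the disc. We construct a uniformly bounded $y_\tau$ with $\mathbb E|y_\tau-y|=O(\tau)$ and
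$$p_0\big(\mathbb EP(y_\tau)-\mathbb EP(y)\big)=-\tfrac\tau4\nabla^2P(0)\qquad(\deg P\le3).\tag{19}$$

Use affine coordinates in which $y$ is centered with identity covariance. Then (19) prescribes mean zero and $O(\tau)$ changes of the second and third moments. After a linear map $I+O(\tau)$, only the third moments need changing. For this, replace $y$ with probability $\tau$ by a centered variable $\zeta$ with identity covariance and suitable bounded third moments.

Such a $\zeta$ exists and can be taken uniformly bounded. Put $u_k=2^{-1/2}(\cos\frac{k\pi}4,\sin\frac{k\pi}4)$ and $\zeta=\sum_{k=1}^4\xi_ku_k$, with independent standardized two-point variables $\xi_k$. Their third moments are arbitrary, $\sum u_ku_k^T=I$, and the tensors $u_k^{\otimes3}$ span the symmetric 3-tensors.

Define $\tilde x$ by replacing the component $y$ of $x$ by $y_\tau$. By (19), $x'$ has the required mean and covariance. Taylor expansion gives, with errors $O(\tau\|D^4\varphi\|_\infty)$,
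$$\mathbb E\varphi(\tilde x)-\mathbb E\varphi(x)\approx-\tfrac\tau4\nabla^2\varphi(0),\qquad\mathbb E\varphi(x')-\mathbb E\varphi(\tilde x)\approx\tfrac\tau4\mathbb E\nabla^2\varphi(\tilde x)\approx\tfrac\tau4\nabla^2\varphi(0).$$
The last step uses only that $\tilde x$ is centered with bounded variance. Adding the two relations proves the lemma. ∎

Fix $t=N^{-1/100}$ and $\tau=2t$. Let $\widetilde X$ and $X'$ be the matrices built from $\tilde x$ and $x'$. The laws of $x$ and $x'$ are uniformly square integrable.

### 6.2 A resolvent bound

For a rectangular matrix $Y$, put $B_\eta(Y)=\eta(Y^*Y+\eta^2)^{-1}$. Let $Y^{(I)}$ be $Y$ with the rows in $I$ removed. If $r_i$ is row $i$, Schur's formula reads
$$1/B_\eta(Y^*)_{ii}=\eta+r_iB_\eta(Y^{(i)})r_i^*.\tag{20}$$

**Lemma 8.** *Fix $r<1$ and a small $\varepsilon>0$. Let $A$ have independent entries, each distributed as $x/\sqrt N$ or $x'/\sqrt N$, except that one entry may be an arbitrary constant. Let $Y=A-z$ with $|z|\le r$. Then w.o.p., uniformly in these choices, all diagonal entries of $B_\eta(Y)$, $B_\eta(Y^*)$ and $B_\eta(Y^{(i)})$ are $O(1)$ for $N^{-1+\varepsilon}\le\eta\le1$.*

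*Proof.* Let $\xi$ be a row or column of $Y$, or of a minor, and let $0\le P\le N^{1-\varepsilon}$ be independent of it. For each fixed $\delta>0$,
$$\xi^*P\xi\ge(1-\delta)\langle P\rangle-\delta\quad\text{w.o.p.}\tag{21}$$

To prove this, condition on the positions and values of the entries of $A$ in $\xi$ that exceed $K/\sqrt N$, where $K=K(\delta)$ is large. By Chernoff's bound, w.o.p. these positions and the exceptional one carry at most $\frac\delta2\langle P\rangle+\frac\delta4$ of the normalized trace. The other coordinates are independent, lie in discs of radius $K/\sqrt N$, and have variance at least $(1-\delta/4)/N$. This bounds the conditional mean of $\xi^*P\xi$ from below. Talagrand's convex concentration inequality [21] shows that w.o.p. $\|P^{1/2}\xi\|$ is within $N^{-\varepsilon/4}$ of its conditional $L^2$ norm. This gives (21).

Put $v=\langle B_\eta(Y)\rangle$, $w=\eta+v$ and $c_0=\frac13\sqrt{1-r^2}$. Suppose that, at a given $\eta$, we have $w\ge c_0$ w.o.p. This is true at $\eta=1$.

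By interlacing, deleting $O(N^{\varepsilon/2})$ rows or columns, and possibly taking the adjoint, changes $v$ by $o(1)$. So (20) and (21) show that, for any fixed minor $Y'$ of this kind or its adjoint, w.o.p.
$$B_\eta(Y')_{jj}\le(1+o(1))/w.\tag{22}$$
In particular $w=O(1)$.

Partition the rows into blocks $I$ of size comparable to $N^{\varepsilon/2}$, and let $P=B_\eta(Y^{(I)})$. For $i\in I$ we have $B_\eta(Y^{(i)})\le P$, so
$$B_\eta(Y^*)_{ii}\ge(\eta+\delta+r_iPr_i^*)^{-1}.$$
Given $Y^{(I)}$, the right sides are independent and bounded by $1/\delta$. Apart from the exceptional row, $r_iPr_i^*$ has conditional mean $\langle P\rangle+|z|^2P_{ii}$.

Apply Jensen's inequality, Hoeffding's inequality and (22), and average over the blocks. Since $\delta$ is arbitrary, w.o.p.
$$w\ge v\ge(w+|z|^2/w)^{-1}-o(1).$$
Hence $w^2+|z|^2\ge1-o(1)$, so $w\ge2c_0$. Halving $\eta$ changes $B_\eta$ by at most a factor of two. The hypothesis therefore holds at $\eta/2$. Induction and (22) prove the lemma. ∎

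Let
$$\mathcal G(\eta)=\begin{pmatrix}-i\eta&Y\\Y^*&-i\eta\end{pmatrix}^{-1}.$$
Its imaginary part is $\operatorname{diag}(B_\eta(Y^*),B_\eta(Y))$. The function $\eta\operatorname{Im}\mathcal G_{aa}$ is increasing, and $|\partial_\eta\mathcal G_{ab}|\le\eta^{-1}(\operatorname{Im}\mathcal G_{aa}\operatorname{Im}\mathcal G_{bb})^{1/2}$. Integrating down from $\eta=1$ gives
$$\max_{a,b}|\mathcal G_{ab}(\eta_0)|\lesssim N^{2\varepsilon}\quad\text{w.o.p.},\qquad\eta_0=N^{-1-\varepsilon}.\tag{23}$$

### 6.3 Comparison of $X$ and $X'$

Take $\varepsilon=10^{-3}$ and a real $f\in C_c^\infty(\mathbb C)$. With $Y_\zeta=A-z_0-\zeta/\sqrt N$, define
$$\mathcal L_\eta(A)=\frac1{4\pi}\int\nabla^2f(\zeta)\log\det(Y_\zeta^*Y_\zeta+\eta^2)\,d^2\zeta.$$
Girko's formula says that $\mathcal L_0=\sum_jf(\sqrt N(\lambda_j-z_0))$.

Replace the entries of $X$ by those of $X'$, one at a time. At a given step, let $\varphi(b)$ be the expectation of $e^{i\mathcal L_{\eta_0}}$ when the current entry equals $b/\sqrt N$.

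A $k$th derivative of the log determinant in this entry is a homogeneous polynomial of degree $k$ in the entries of $\mathcal G(\eta_0)$. The bound (23) is uniform in $b$, and $\|\mathcal G\|\le\eta_0^{-1}$ always holds. Hence $\|D^4\varphi\|_\infty\lesssim N^{-2+8\varepsilon}$. By Lemma 7,
$$\big|\mathbb Ee^{i\mathcal L_{\eta_0}(X)}-\mathbb Ee^{i\mathcal L_{\eta_0}(X')}\big|\lesssim tN^{8\varepsilon}\to0.\tag{24}$$

We next show that $\mathcal L_{\eta_0}(A)-\mathcal L_0(A)\to0$ in probability for $A=X$ and $A=X'$. Fix $\zeta$, and let $s_k$ be the singular values of $Y=Y_\zeta$.

Let $\nu$ be a unit kernel vector of $Y^{(i)}$, chosen independently of $r_i$. Then $B_\eta(Y^{(i)})\ge\nu\nu^*/\eta$. Use (20) and Lemma 8 at $\eta_1=N^{-1+\varepsilon/4}$. W.o.p.,
$$\|\nu\|_\infty^2\lesssim\eta_1,\qquad\eta_0B_{\eta_0}(Y^*)_{ii}\le\min\big(C\eta_1,\ \eta_0^2/|r_i\nu|^2\big).$$

Nonsingular covariance and uniform square integrability give a constant $c>0$ such that every real projection of $x$ or $x'$ puts mass at most $1-c$ on each interval of length $c$. The Kolmogorov–Rogozin inequality [20] then gives $\mathbb P(|r_i\nu|\le N^{-1/2-\varepsilon/2})\lesssim N^{-\varepsilon/2}$. Summing over $i$,
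$$\mathbb E\sum_k\frac{\eta_0^2}{s_k^2+\eta_0^2}\lesssim N^{-\varepsilon/4}.\tag{25}$$

There is a constant $C_1$ such that $\mathbb P(s_{\min}\le N^{-C_1})\lesssim N^{-10}$. For $X$ this is [22, Theorem 2.1], which holds for i.i.d. entries of finite nonzero variance and any deterministic shift of polynomial norm. For $X'$ it follows from the Gaussian component, by bounding the distance from each row to the span of the others.

Put $E(\zeta)=\sum_k\log(1+\eta_0^2/s_k^2)$. When $s_{\min}>N^{-C_1}$, it is at most $C\log N$ times the sum in (25). The event $\|A\|\le N$ has probability tending to one. On it, $\int_{\operatorname{supp}f}E^2\lesssim N^3$, because $\log|\cdot|$ is locally square integrable. Cauchy–Schwarz then handles the set where $s_{\min}\le N^{-C_1}$. Thus $\int_{\operatorname{supp}f}E\to0$ in probability.

By (24), it now suffices to prove Theorem 3 for $X'$.

### 6.4 The matrix with a Gaussian component

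For a matrix $A$, put $Y=A-z$, $H=(YY^*+\eta^2)^{-1}$ and $\widetilde H=(Y^*Y+\eta^2)^{-1}$. Define
$$v=\eta\langle H\rangle,\qquad\alpha=\eta^2\langle H\widetilde H\rangle,\qquad b=\eta\langle H^2Y\rangle,\qquad\gamma=\eta^2\langle H^2\rangle.$$
For a $2\times2$ matrix $B$, let $K_A(B)$ be the $2\times2$ matrix of normalized block traces of $\mathcal G(\eta_1)(B\otimes I)\mathcal G(\eta_2)$. Let $F=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

We use [15, Theorem 2.1] with its parameter $\epsilon=0.31$. The norm bound and the restriction $\eta\le10$ are made explicit in [17, Definition 1.2].

**Theorem (Maltsev–Osman).** *Let $A=A_N$ be deterministic, with $\|A\|\le N$. Suppose that for each $r<1$, uniformly in $|z|\le r$ and $\eta,\eta_1,\eta_2\in[N^{-0.19},10]$,*
$$v\asymp1,\quad\alpha\asymp1,\quad\eta\gamma\asymp1,\quad|b|\lesssim1,\quad\|K_A(F)\|+\|K_A(F^*)\|\lesssim1.\tag{26}$$
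*Let $t=N^{-1/100}$ and $|z_0|<1$, and let $G$ be complex Ginibre. Evaluate $\sigma=\alpha+|b|^2/\gamma$ at $z_0$ and at the positive solution of $\eta=tv(\eta)$. Then all correlation functions of the points $\sqrt{N\sigma}\,(\lambda_j(A+\sqrt tG)-z_0)$ converge locally uniformly to those of the process in Theorem 3.*

Write $X'=A+\sqrt tG_2$ with $A=\widetilde X+\sqrt tG_1$, where $G_1,G_2$ are independent complex Ginibre matrices. We will show that $A$ satisfies (26) with probability tending to one, and that $\sigma\to1$ in probability.

This will prove Theorem 3. Indeed, every subsequence has a further subsequence along which these statements hold almost surely, and we can apply the theorem conditionally on $A$. The limit process is determined by its correlation functions.

*Step 1: subordination.* We use matrix-valued Stieltjes transforms, as in [10]. Let $E=I_2\otimes F$. For $Z\in M_4(\mathbb C)$, define
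$$\mathcal H(W)=E\otimes W+E^*\otimes W^*,\qquad\mathcal S(Z)=EZE^*+E^*ZE,$$
$$g_W(Z)=(\mathrm{id}\otimes N^{-1}\mathrm{Tr})(\mathcal H(W)-Z\otimes I)^{-1}.$$

Let $W$ be any deterministic matrix, and let $s\le2$. W.o.p., uniformly in $\|Z\|\le N$ and $\operatorname{Im}Z\ge\eta$ with $\eta\in[N^{-1},1]$,
$$g_{W+V}(Z)=g_W\big(Z+s\mathcal S(g_{W+V}(Z))\big)+O(\rho\,\eta^{-4})\tag{27}$$
in each of the following cases.

1. $V=\sqrt s\,G$ with $G$ complex Ginibre, and $\rho=N^{-0.99}$.
2. $V$ has independent centered entries bounded by $2N^{-1/4}$, and $\rho=N^{-1/4}$. At most $N^{7/4}$ entries vanish identically, and the others have variance $s/N$.

To prove (27), write $\mathcal R=(\mathcal H(W+V)-Z)^{-1}$, $g=g_{W+V}(Z)$ and $\mathcal M=(\mathcal H(W)-Z-s\mathcal S(\mathbb Eg))^{-1}$. Both inverses have norm at most $1/\eta$, and
$$\mathcal M-\mathcal R=\mathcal M\big[\mathcal H(V)+s\mathcal S(\mathbb Eg)\big]\mathcal R.$$
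In the partial trace, $V_{ij}$ multiplies $u_{ij}=N^{-1}\sum_k\mathcal M_{ki}E\mathcal R_{jk}$, where subscripts denote $4\times4$ blocks. There is an analogous term for $\bar V_{ij}$. By Cauchy–Schwarz, the $n$th derivatives of $u_{ij}$ in $V_{ij}$ are $O(N^{-1}\eta^{-2-n})$. Therefore
$$\mathbb E[V_{ij}u_{ij}]=\mathbb E|V_{ij}|^2\,\mathbb E\bar\partial u_{ij}+\mathbb EV_{ij}^2\,\mathbb E\partial u_{ij}+O\big(N^{-1}\eta^{-4}\mathbb E|V_{ij}|^3\big).$$

If all variances are $s/N$, the first terms cancel the contribution of $s\mathcal S(\mathbb Eg)$, up to $O(\eta^{-2}\mathbb E\|g-\mathbb Eg\|)$. In case 1 there are no other terms. In case 2 there are three further errors.

* The vanishing entries contribute $O(N^{-1/4}\eta^{-3})$.
* The second terms contribute at most $CN^{-2}\eta^{-2}\sum_{i,j}\mathbb E\|\mathcal R_{ji}\|\lesssim N^{-1/2}\eta^{-3}$.
* The remainders contribute $O(N^{-1/4}\eta^{-4})$.

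Finally, $\|g-\mathbb Eg\|\le N^{-0.99}\eta^{-2}$ w.o.p. in case 1, by Gaussian concentration. In case 2, changing a row changes $g$ by $O(1/(N\eta))$, so the bounded differences inequality gives $\|g-\mathbb Eg\|\le N^{-0.49}\eta^{-1}$ w.o.p. These transforms are $O(\eta^{-2})$-Lipschitz in $Z$. We may thus replace $\mathbb Eg$ by $g$ and obtain uniformity from a net. This proves (27).

*Step 2: the large entries.* Following the idea in [1], condition on the positions and values of the entries with $|\tilde x_{ij}|>N^{1/4}$. Let $W$ be the conditional mean of $\widetilde X$. Finite variance gives $\mathbb E\|W\|_2^2/N\to0$. With probability tending to one, $\widetilde X-W$ falls under case 2, with $s\to1$.

We can therefore apply (27) twice, from $A$ to $\widetilde X$ and from $\widetilde X$ to $W$. Take
$$Z=\begin{pmatrix}Z_1&hB\\0&Z_2\end{pmatrix},\qquad Z_k=\begin{pmatrix}i\eta_k&z\\\bar z&i\eta_k\end{pmatrix},\qquad h=\min(1,\eta_1,\eta_2),\qquad\|B\|\le1.$$
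The upper right block of $g_A(Z)$ is $hK_A(B)$. The map $\mathcal S$ acts on each $2\times2$ block by exchanging its diagonal entries and deleting the others. We use the same symbol for this action. Hence (27) gives
$$v_{W+V}(\eta)=v_W(\eta+sv_{W+V}(\eta))+o(1),$$
$$K_{W+V}(B)=K_W\big(B+s\mathcal SK_{W+V}(B)\big)+o(1),$$
with $K_W$ evaluated at $\eta_k+sv_{W+V}(\eta_k)$, provided $\rho h^{-5}\to0$. This holds in case 1 for $h\ge N^{-0.19}$, and in case 2 for $h\ge t^2$.

From now on all estimates are uniform in $|z|\le r$ and $\eta,\eta_k\in[N^{-0.19},10]$, and hold with probability tending to one. Put
$$v=v_A(\eta),\qquad w=\eta+v,\qquad u=(w^2+|z|^2)^{-1},\qquad c_0=\tfrac12\sqrt{1-r^2}.$$

Suppose $w\ge c_0$. The intermediate parameter $\eta+tv$ is then at least $t^2$, so both steps apply. The bound $v_W(\eta')\le1/\eta'$ shows that $v=O(1)$, and the final parameter is $w+o(1)$. Since $\|W\|_2^2/N\to0$, the resolvent identity lets us replace $W$ by zero. We obtain
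$$v=wu+o(1).\tag{28}$$

At $w=c_0$ this contradicts $v\le w$. By continuity from $\eta=10$, we have $w>c_0$ throughout. Thus $v\asymp1$ and $u\le1+o(1)$. Also $u=1+o(1)$ whenever $\eta\to0$. Combining the two equations for $K$ gives
$$K_A(B)=M_1\big(B+\mathcal SK_A(B)\big)M_2+o(1+\|K_A(B)\|),\tag{29}$$
where $M_k$ is the value at $\eta_k$ of
$$M=u\begin{pmatrix}iw&-z\\-\bar z&iw\end{pmatrix}.$$

*Step 3: equal parameters.* Let $\eta_1=\eta_2$ and $B\in\{I,F,F^*\}$. The two diagonal entries of $K_A(B)$ equal a common number $k$, because both are the same derivative of $iv$. So $\mathcal SK_A(B)=kI$, and (29) gives
$$d\,k=(MBM)_{11}+o(1+|k|),\qquad d=1-u^2(|z|^2-w^2)=1-u+2u^2w^2\gtrsim1.$$
Hence $K_A(B)=O(1)$.

We have $K_A(F)_{11}=i\bar b$ and $K_A(F)_{12}=-\alpha$. Thus $b=O(1)$, and substitution in (29) yields
$$\alpha=u^2w^2\big(1+2u^2|z|^2/d\big)+o(1).$$
So $\alpha\asymp1$, and $\alpha=1+o(1)$ when $\eta\to0$.

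We always have $\eta\gamma\le v$. For small $\eta$, the identity $2\eta\gamma=v-\eta K_A(I)_{11}$ gives $\eta\gamma\gtrsim1$. For the remaining $\eta$, use $\gamma\ge v^2$. The solution of $\eta=tv(\eta)$ is comparable to $t$, and therefore $\sigma\to1$.

*Step 4: unequal parameters.* Let $B\in\{F,F^*\}$. By (29), it suffices to bound the diagonal of $K_A(B)$. Let $g(\eta)$ be the matrix of normalized block traces of $\mathcal G(\eta)$, and let $J=\operatorname{diag}(1,-1)$. The resolvent identity and the symmetry $\mathcal G(\eta)J=-J\mathcal G(-\eta)$ give
$$\operatorname{Tr}K_A(B)=\frac{\operatorname{Tr}[(g(\eta_1)-g(\eta_2))B]}{i(\eta_1-\eta_2)},\qquad\operatorname{Tr}K_A(B)J=-\frac{\operatorname{Tr}[J(g(\eta_1)-g(-\eta_2))B]}{i(\eta_1+\eta_2)}.$$
Only the off-diagonal entries of $g$ appear. They are even in $\eta$, and they are uniformly Lipschitz on $[N^{-0.19},10]$ because $g'=iK_A(I)$ at equal parameters. Both traces are therefore bounded. This establishes (26) and proves Theorem 3. ∎
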